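# Vanishing viscosity and large deviations across discontinuities of arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vanishing viscosity method converges for convex coercive Hamiltonians with subanalytic discontinuities, in every dimension. Interfaces may cross, branch or form cusps. The limit is the value function of a Bolza problem, whose Lagrangian we compute from a cell problem when the singularities are conical. We deduce the Freidlin–Wentzell large deviation principle for diffusions whose drift has such discontinuities. In contrast with the case of one interface, the limit need not be the maximal Ishii solution, and it depends on the viscosity matrix. For discontinuities that are only Whitney stratified, it need not exist.

## 1. Introduction

Consider
$$u^\varepsilon_t-\varepsilon\operatorname{tr}(a(x)D^2u^\varepsilon)+H(x,Du^\varepsilon)=0\ \text{ in }(0,\infty)\times\mathbb R^n,\qquad u^\varepsilon(0,\cdot)=g.\tag{1}$$
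When $H$ is discontinuous in $x$, the equation with $\varepsilon=0$ generally has many viscosity solutions in Ishii's sense. Does $u^\varepsilon$ converge, and to which solution?

### Previous results

For one flat interface and $a=I$, Imbert and Nguyen [IN] proved convergence to the maximal Ishii solution, which had been identified in [BBC]. Barles, Briani, Chasseigne and Imbert [BBCI] simplified the proof. Lions and Souganidis [LS] treated nonconvex Hamiltonians at junctions. The monograph [BC] gives a full account of this codimension-one theory.

In higher codimension, Bressan and Hong [BH] and Barles and Chasseigne [BC] prove uniqueness once a Hamiltonian is *prescribed* on each stratum. This does not determine whether viscosity selects such Hamiltonians. To my knowledge, convergence was open even for four convex Hamiltonians $H^i(p)$ on the four quadrants of the plane.

Small-noise large deviations are known for coefficients that jump across one hyperplane, by Boué, Dupuis and Ellis [BDE] and Chiang and Sheu [CS1, CS2]. The preprint [DEO] treats a special monotone drift that jumps across the coordinate hyperplanes. For lattice models in orthants, see Dupuis and Ellis [DE] and Ignatiouk-Robert [I], who gives a spectral formula for the local rate.

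### New results

We make three assumptions.

**(A)** The matrix $a$ is symmetric, bounded, Lipschitz and uniformly positive definite.

**(H)** $H$ is Borel and convex in $p$, and $\alpha|p|-C_0\le H(x,p)\le C_0(1+|p|^2)$ with $\alpha>0$.

**(G)** $H(x,p)=F(x,\beta(x),p)$, where $\beta$ takes values in a compact set $\Xi\subset\mathbb R^d$ and $F$ is continuous and convex in $p$. Near each point $\bar x$ we have $\beta=\beta_{\bar x}\circ\Phi$. Here $\Phi$ is a local $C^1$ diffeomorphism, normalized by $\Phi(\bar x)=0$ and $D\Phi(\bar x)=I$, and $\beta_{\bar x}:\mathbb R^n\to\Xi$ is definable in a polynomially bounded o-minimal expansion of the real field.

Every bounded semialgebraic or subanalytic $\beta$ qualifies. In particular, (G) holds if $H=H^i(x,p)$ on $\Omega_i$, where the $H^i$ are continuous and convex in $p$ and $(\Omega_i)$ is any finite subanalytic partition. No transversality is required.

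The solution $u^\varepsilon$ is defined in Section 2 for every bounded uniformly continuous $g$.

**Theorem 1 (convergence).** Assume (A), (H), (G). There is a Borel function $L:\mathbb R^n\times\mathbb R^n\to[-C_0,\infty]$ such that, for every bounded uniformly continuous $g$, the solutions $u^\varepsilon$ converge locally uniformly as $\varepsilon\to0$ to
$$u(t,x)=\min_{\gamma(0)=x}\{A(\gamma)+g(\gamma(t))\},\qquad A(\gamma)=\int_0^tL(\gamma,\dot\gamma)\,ds.\tag{2}$$
Here $A(\gamma)=\infty$ if $\gamma$ is not absolutely continuous.

Call $\beta$ *conical* if $\mathbb R^n$ is a countable disjoint union of $C^1$ submanifolds, with tangent space $T_x$ at $x$, and the maps in (G) can be chosen so that
$$\beta_x(sy+v)=\beta_x(y)\qquad(s>0,\ v\in T_x).$$
Examples are polyhedral partitions and their $C^1$ diffeomorphic images. For $p\in T_x$, let $\Lambda_x(p)$ be the infimum of the numbers $\lambda$ for which
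$$-\operatorname{tr}(a(x)D^2w(y))+F(x,\beta_x(y),p+Dw(y))\le\lambda\quad\text{in }\mathcal D'(\mathbb R^n)\tag{3}$$
has a Lipschitz solution $w$ invariant under translations by $T_x$.

**Theorem 2 (identification).** If moreover $\beta$ is conical, then in (2) one may replace $L$ by
$$\bar L(x,v)=\sup_{p\in T_x}\{-p\cdot v-\Lambda_x(p)\}.$$

**Theorem 3 (large deviations).** Assume (A). Let $b(x)=B(x,\beta(x))$ be bounded, with $B$ continuous and $\beta$ as in (G). Then the solutions of
$$dX^\varepsilon=b(X^\varepsilon)\,dt+\sqrt{2\varepsilon}\,a^{1/2}(X^\varepsilon)\,dW,\qquad X_0^\varepsilon=x,$$
satisfy the large deviation principle in $C([0,T];\mathbb R^n)$ with speed $1/\varepsilon$. The rate function is good. On paths starting at $x$, it is the action $A$ associated with $H(x,p)=a(x)p\cdot p-b(x)\cdot p$.

**Theorem 4 (new phenomena in codimension two).** Let $n=2$ and $g=0$.

1. There is an $H$ satisfying (H), independent of $x$ on each quadrant, for which the limit depends on the constant matrix $a$. For $a=I$ it is neither the maximal nor the minimal Ishii solution.
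2. There is an $H$ satisfying (H), independent of $x$ on each stratum of a finite smooth Whitney stratification, for which $u^\varepsilon(1,0)$ has no limit when $a=I$.

Some one-interface results allow nonconvex $H$ or discontinuous $a$. We do not treat those cases.

### Method

Dal Maso and Frankowska [DF] compare a supersolution with a value function without doubling variables and without continuity in $x$. They differentiate a squared distance. Its gradient is a normal vector, to which the scalar Hamiltonian inequality applies. This produces a contingent direction, and then a trajectory.

In our problem the Lagrangian is not known in advance. In Section 4 we apply their device to the vector $(u-\psi_j)_j$, where the $\psi_j$ are limits of stationary viscous subsolutions. We obtain one trajectory that works for all such $\psi_j$ simultaneously. This proves (2) for every subsequential limit, even for measurable $H$.

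It remains to show that the class of limit subsolutions does not depend on the subsequence. Sections 5–7 do this by induction on the dimension, using Lipschitz stratifications and gluing over all scales between $\varepsilon$ and $1$.

Throughout, $\omega_r$ is an even mollifier supported in $B(0,r)$, and $K_\delta=K+\bar B(0,\delta)$. Differential inequalities for Lipschitz functions hold in the sense of distributions, which is meaningful because $a$ is Lipschitz.

## 2. Lipschitz bounds

**Lemma 1.** Assume (A) and (H). There is $\varepsilon_0>0$ such that, for $g\in C_b^2$ and $\varepsilon<\varepsilon_0$, problem (1) has a unique Lipschitz solution. It belongs to $W^{2,1}_{q,\rm loc}$ for all $q<\infty$, and its Lipschitz constant in $(t,x)$ is bounded independently of $\varepsilon$.

*Proof.* The difference of a subsolution and a supersolution with bounded spatial gradients satisfies a linear parabolic inequality with bounded drift. This gives comparison and uniqueness.

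For $R\ge\alpha$, the function $H^R(x,p)=\inf_q\{H(x,q)+R|p-q|\}$ satisfies (H) with the same constants. It equals $H$ on any given ball of momenta when $R$ is large. So it suffices to obtain bounds for $H^R$ that are independent of $R$.

Picard iteration and linear theory give a strong solution $u$ whose gradient is bounded on bounded time intervals. Comparison with $g\pm Ct$ and with time translates gives $|u_t|\le C$. For a.e. $t$, the Lipschitz function $w(y)=u(t,\varepsilon y)/\varepsilon$ therefore satisfies
$$\alpha|Dw|-C\le\operatorname{tr}(\tilde aD^2w)\le C(1+|Dw|^2),\qquad\tilde a(y)=a(\varepsilon y).$$
Testing the first inequality with $\zeta=e^{-\kappa|y-z|}$ gives
$$(\alpha-C\kappa-C\varepsilon)\int|Dw|\zeta\le C\int\zeta,$$
where the constants on the left depend only on $a$ and $n$. For small $\kappa$ and $\varepsilon$ we obtain $\int_{B(z,2)}|Dw|\le C$ for all $z$.

Thus $\omega_1*w$ has uniformly bounded first and second derivatives, and $v=w-\omega_1*w$ satisfies
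$$\|v\|_{L^1(B(z,1))}\le C,\qquad|\operatorname{tr}(\tilde aD^2v)|\le C(1+|Dv|^2).$$
Put $m=\sup|v|<\infty$. For a large fixed $\mu$, the functions $f=e^{\mu(\pm v-m)}\le1$ satisfy $\operatorname{tr}(\tilde aD^2f)\ge-Cf$. The local maximum principle [GT, Theorem 9.20] and Chebyshev's inequality give
$$f(z)\le C\int_{B(z,1)}f\le C(e^{-\mu m/2}+1/m).$$
The supremum of the left side over $z$ and the two signs is $1$, so $m\le C$. The interior gradient estimate for bounded solutions under quadratic growth [LU, Ch. 4, §3] now bounds $Dv$, and hence $Dw$. ∎

The map $g\mapsto u^\varepsilon$ is nonexpansive in the supremum norm. We extend it by continuity to bounded uniformly continuous $g$.

## 3. Limit subsolutions

A *medium* is a sequence of operators
$$\mathcal N_k\phi=-\varepsilon_k\operatorname{tr}(aD^2\phi)+H_k(x,D\phi),\qquad\varepsilon_k\to0^+.$$
Here $a$ satisfies (A), and the $H_k$ are Borel, convex in $p$, and bounded on bounded sets of $p$ uniformly in $k$ and $x$.

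Let $K\subset\mathbb R^n$ be compact and convex. A *$(K,\lambda)$-subsolution* at index $k$ is a locally Lipschitz function $\phi$ with $D\phi\in K$ a.e. and $\mathcal N_k\phi\le\lambda$. By convexity, averages and locally uniform limits of such functions, at a fixed index, are again $(K,\lambda)$-subsolutions.

**Definition.** For $U$ open, $\mathcal S(U,K,\lambda)$ is the set of $\psi\in C(U)$ with the following property. For every $\delta>0$, every $U'\Subset U$ and all large $k$, there is a $(K_\delta,\lambda+\delta)$-subsolution on $U'$ that is uniformly within $\delta$ of $\psi$.

Restricting $k$ to an infinite set $\sigma\subset\mathbb N$ defines $\mathcal S_\sigma\supset\mathcal S$. The medium is *stable* in an open set $O$ if $\mathcal S_\sigma(U,K,\lambda)=\mathcal S(U,K,\lambda)$ for all $\sigma,K,\lambda$ and all $U\subset O$.

The definition gives a *closure property*: if, for every $\delta>0$, $\psi$ is a locally uniform limit of elements of $\mathcal S(U,K_\delta,\lambda+\delta)$, then $\psi\in\mathcal S(U,K,\lambda)$.

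**Lemma 2 (gluing).** Let $(\chi_j)$ be a smooth locally finite partition of unity, and let $\phi_j$ be a $(K,\lambda)$-subsolution near $\operatorname{supp}\chi_j$. Suppose that, for some function $f$,
$$\sum_j\Big[|\phi_j-f|\big(|D\chi_j|+\varepsilon_k|D^2\chi_j|\big)+\varepsilon_k|D\chi_j|\Big]\le E\le1.$$
Then $\phi=\sum\chi_j\phi_j$ is a $(K_E,\lambda+CE)$-subsolution. The constant $C$ depends only on bounds for $K$, for $a$, and for $H_k$ on $K_2$.

*Proof.* We have
$$D\phi=\sum\chi_jD\phi_j+\sum(\phi_j-f)D\chi_j,$$
$$\operatorname{tr}(aD^2\phi)=\sum\big[\chi_j\operatorname{tr}(aD^2\phi_j)+2aD\chi_j\cdot D\phi_j+(\phi_j-f)\operatorname{tr}(aD^2\chi_j)\big].$$
Now use that $H_k(x,\cdot)$ is convex and uniformly Lipschitz on $K_1$. ∎

Taking $f=\psi$ shows that *membership in $\mathcal S(\cdot,K,\lambda)$ is a local property*.

We also need *logarithmic gluing*. Let $\phi,\phi'$ be $(K,\lambda)$-subsolutions on the annulus
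$$\mathcal A(z,r)=\{r/N<|x-z|<r\},\qquad r/N\ge\varepsilon_k,$$
with $|\phi-\phi'|\le C|x-z|$. Take a radial cutoff that passes from $1$ to $0$ inside the annulus and satisfies $|D^j\chi|\le C|x-z|^{-j}/\log N$ for $j=1,2$. Lemma 2 then joins $\phi'$ to $\phi$ with
$$E\le C/\log N.\tag{4}$$

## 4. Every subsequential limit is a value function

In this section we assume only (A) and (H). Fix $\varepsilon_k\to0$ and take $H_k=H$.

Call $(B,\psi,\lambda)$ *admissible* if $B$ is an open ball and $\psi\in\mathcal S(B,K,\lambda)$ for some $K$. Such a $\psi$ is Lipschitz. For a continuous path $\gamma$, define
$$A(\gamma)=\sup\sum_i\big[\psi_i(\gamma(t_i))-\psi_i(\gamma(t_{i+1}))-\lambda_i(t_{i+1}-t_i)\big].\tag{5}$$
The supremum is over partitions of the time interval and admissible triples with $\gamma([t_i,t_{i+1}])\subset B_i$.

The functional $A$ is lower semicontinuous. It is additive under concatenation, because refining a partition while keeping the triples does not change the sum. The choice $\psi(x)=-p\cdot x$, $\lambda=C_0(1+|p|^2)$ gives
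$$A(\gamma)\ge\int\Big(\frac{|\dot\gamma|^2}{4C_0}-C_0\Big)ds,$$
with $A=\infty$ outside $H^1$. So $A$ has compact sublevel sets among paths with a given starting point.

For each rational ball $B$ and rational $\lambda$, choose a countable set of admissible $\psi$ that is dense for locally uniform convergence. Add the triples $(B,0,C_0)$ and enumerate the resulting family. It suffices in (5). Set
$$L(x,v)=\sup_{j:\,x\in B_j}\{-D_\uparrow\psi_j(x)(v)-\lambda_j\},\qquad D_\uparrow\psi(x)(v)=\liminf_{h\downarrow0}\frac{\psi(x+hv)-\psi(x)}h.$$

For absolutely continuous $\gamma$, the chain rule gives $A(\gamma)\le\int L(\gamma,\dot\gamma)$. Conversely, if $A(\gamma)<\infty$, then $s\mapsto A(\gamma|_{[0,s]})+C_0s$ is nondecreasing, and its derivative is at least $L(\gamma,\dot\gamma)+C_0$ a.e. Hence
$$A(\gamma)=\int L(\gamma,\dot\gamma)\,ds.$$

**Proposition 3.** If $g\in C_b^2$ and $u_k:=u^{\varepsilon_k}\to u$ locally uniformly, then $u$ is given by (2) with the action (5).

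*Proof.* **Upper bound.** Mollify $u_k$ and $u$ forward in time, obtaining $v_k$ and $v$. Jensen's inequality gives $\mathcal N_kv_k(s,\cdot)\le-\partial_sv_k(s,\cdot)$. Also $\partial_sv_k\to\partial_sv$ locally uniformly, and $\partial_sv$ is Lipschitz. Therefore
$$\big(B,\ v(s,\cdot),\ \sup\nolimits_B(-\partial_sv(s,\cdot))\big)$$
is admissible for every ball $B$ and every $s\ge0$. Use these triples in (5), with $s=t-t_i$, small balls and fine partitions. Telescoping gives
$$v(t,\gamma(0))-v(0,\gamma(t))\le A(\gamma).$$
Removing the mollification gives $u(t,\gamma(0))\le A(\gamma)+g(\gamma(t))$.

**One step of an optimal path.** Choose a measurable $b_k(t,x)\in\partial_pH(x,Du_k(t,x))$. By Lemma 1, $|b_k|\le R$ for some $R$ independent of $k$. Put
$$\mathcal L_k=\partial_t-\varepsilon_k\operatorname{tr}(aD^2)+b_k\cdot D.$$
To each admissible triple associate $G(t,x)=u(t,x)-\psi(x)+\lambda t$.

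Fix $x_0$, $0<h\le t_0$, and finitely many triples, indexed by $j=1,\dots,m$, whose balls contain $\bar B(x_0,(R+1)h)$. We claim that some $x_1$ satisfies
$$|x_1-x_0|\le Rh,\qquad G_j(t_0-h,x_1)\le G_j(t_0,x_0)\quad(1\le j\le m).\tag{6}$$

Work on the cylinder $[t_0-h,t_0]\times\bar B(x_0,(R+1)h)$. Take equi-Lipschitz $\psi_j^k\to\psi_j$ with $\mathcal N_k\psi_j^k\le\lambda_j+o(1)$, and put $G_j^k=u_k-\psi_j^k+\lambda_jt$. Convexity of $H$ gives
$$\mathcal L_kG_j^k\ge-o(1).$$
The same inequality holds for $G_0^k=(|x-x_0|^2+\varepsilon_k)^{1/2}+Rt$, which converges to $G_0=|x-x_0|+Rt$.

Following [DF], consider half the squared distance from $(G_j^k)_j$ to the target orthant:
$$\Theta_k=\tfrac12\sum_{j=0}^m\big(G_j^k-G_j(t_0,x_0)\big)_+^2.$$
The corresponding normal vector has nonnegative components, so the chain rule gives
$$\mathcal L_k\Theta_k\ge\sum_j\big(G_j^k-G_j(t_0,x_0)\big)_+\mathcal L_kG_j^k-C\varepsilon_k\ge-o(1).$$
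By the weak minimum principle, the minimum of $\Theta_k$ on the parabolic boundary is at most $\Theta_k(t_0,x_0)+o(1)=o(1)$. Thus $\lim\Theta_k$ vanishes at some point of that boundary. On the lateral boundary, $G_0-G_0(t_0,x_0)\ge h$. The point therefore lies on the bottom, which proves (6).

**Lower bound.** Fix $(t,x)$ and finitely many admissible triples. Iterate (6) from $(t,x)$ with $h=t/l$, using at each step those triples whose balls contain the required closed ball. Interpolate linearly and let $l\to\infty$ along a subsequence. We obtain an $R$-Lipschitz path from $x$ such that, for each of the triples,
$$\psi(\gamma(s))-\psi(\gamma(s'))-\lambda(s'-s)\le u(t-s,\gamma(s))-u(t-s',\gamma(s'))\tag{7}$$
whenever $\gamma([s,s'])\subset B$.

For each triple, this is a closed condition on the compact set of $R$-Lipschitz paths from $x$. By the finite intersection property, one path satisfies it for all admissible triples. Summing (7) gives $A(\gamma)\le u(t,x)-g(\gamma(t))$. ∎

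## 5. Operations on subsolutions

A *colouring* is a Borel map $c$ into a fixed finite set. Its interface $\Gamma(c)$ is the closed set of points near which $c$ is not constant. A medium is *coloured* if $H_k(x,p)=H^{c_k(x)}(p)$ for fixed finite convex functions $H^i$.

We call $c$ *thin in $U$ at scale $\varepsilon$*, with constant $C_\Gamma$, if
$$\big|\{x\in B(z,\varepsilon):\operatorname{dist}(x,\Gamma(c))<\theta\varepsilon\}\big|\le C_\Gamma\theta\varepsilon^n\qquad(z\in U,\ 0<\theta<1).$$

The next lemma makes a subsolution insensitive to small displacements of the interface, in the spirit of Krylov's shaking of coefficients.

**Lemma 4.** Given $a,(H^i),K,C_\Gamma$ and $\delta>0$, there are $\theta\in(0,1/4)$ and $M$ with the following property. Let $\varepsilon$ be small, or arbitrary if $a$ is constant. Let $c$ be thin in $U$ at scale $\varepsilon$, and let $\phi$ be a $(K,\lambda)$-subsolution in $U$ for $(\varepsilon,c)$. Then there is a $C^2$ function $\hat\phi$ on $\{x:\bar B(x,\theta\varepsilon)\subset U\}$ such that
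$$|\hat\phi-\phi|\le\delta\varepsilon,\qquad D\hat\phi\in K_\delta,\qquad\varepsilon|D^2\hat\phi|\le M,$$
$$-\varepsilon\operatorname{tr}(aD^2\hat\phi)(x)+H^{c(y)}(D\hat\phi(x))\le\lambda+\delta\quad\text{whenever }|y-x|\le\theta\varepsilon.\tag{8}$$

*Proof.* Put $\phi_1=\omega_{\theta\varepsilon}*\phi$ and
$$e(x)=\Big(2-\frac{\operatorname{dist}(x,\Gamma(c)\cap U)}{\theta\varepsilon}\Big)_+.$$
One integration by parts shows that $\operatorname{tr}(aD^2\phi_1)$ and $\omega_{\theta\varepsilon}*\operatorname{tr}(aD^2\phi)$ differ by at most $C\operatorname{Lip}(a)$.

If $\bar B(x,\theta\varepsilon)$ misses $\Gamma(c)$, the colour is constant there and Jensen's inequality applies. Otherwise $e(x)\ge1$. In both cases, the left side of (8) for $\phi_1$ is at most
$$\lambda+C\varepsilon\operatorname{Lip}(a)+C_1e(x),\qquad C_1=2\max_i\max_K|H^i|.$$

Let $z$ be the bounded solution on $\mathbb R^n$ of
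$$z-\operatorname{tr}(a(\varepsilon y)D^2z)=f(y):=C_1e(\varepsilon y).$$
Then $z=\int_0^\infty e^{-t}P_tf\,dt$, where $P_t$ is the associated diffusion semigroup. Gaussian bounds for the kernel and its gradient give
$$\|P_tf\|_{C^1}\le C(1+t^{-3/4})\sup_y\|f\|_{L^{2n}(B(y,1))}.$$
By thinness, $\|z\|_{C^1}\le C\theta^{1/(2n)}$. Since $f$ is Lipschitz, Schauder estimates give $z\in C^2$ and $|D^2z|\le C_\theta$.

Set $\hat\phi(x)=\phi_1(x)-\varepsilon z(x/\varepsilon)$. This cancels the term $C_1e$ and introduces an error of at most $C\|z\|_{C^1}$. Choose $\theta$ small. ∎

**Lemma 5 (change of variables).** Consider two coloured media with the same $\varepsilon_k$ and $H^i$, and with data $(a,c_k)$ and $(a',c_k')$. Suppose $c_k$ is thin in $U$ at scale $\varepsilon_k$, with a fixed constant, for large $k$. Given $K$ and $\delta$, there is $\eta>0$ with the following property; it depends on $U$ and $c_k$ only through the thinness constant.

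Let $\Phi_k:U'\to U$ converge locally uniformly to $\Phi:U'\to U$, and suppose
$$\operatorname{Lip}(\Phi_k-\mathrm{id})\le\eta,\qquad c_k'=c_k\circ\Phi_k\ \text{a.e.},\qquad|a'(y)-a(x)|\le\eta\quad(y\in U',\ x\in U).$$
Then $\psi\in\mathcal S_\sigma(U,K,\lambda)$ implies $\psi\circ\Phi\in\mathcal S'_\sigma(U',K_\delta,\lambda+\delta)$.

*Proof.* Work on relatively compact subsets. Take $(K_{\delta/3},\lambda+\delta/3)$-subsolutions $\psi_k\to\psi$, and apply Lemma 4 with tolerance $\delta/3$. The maps $\tilde\Phi_k=\omega_{\varepsilon_k}*\Phi_k$ satisfy
$$|\tilde\Phi_k-\Phi_k|\le\eta\varepsilon_k,\qquad|D\tilde\Phi_k-I|\le\eta,\qquad\varepsilon_k|D^2\tilde\Phi_k|\le C\eta.$$
If $\eta\le\theta$, then (8) applies at $\tilde\Phi_k(y)$ with the colour $c_k(\Phi_k(y))$. By the chain rule, $\hat\psi_k\circ\tilde\Phi_k$ is a subsolution for the second medium, with additional errors at most $C(1+M)\eta$ in both the gradient constraint and the inequality. Choose $\eta$ small. ∎

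**Lemma 6 (products).** Consider a coloured medium with constant $a$ and $c_k(x_1,x')=c_k^\flat(x')$. For $p_1\in\mathbb R$, form the reduced medium on $\mathbb R^{n-1}$ with colourings $c_k^\flat$, Hamiltonians $H^i(p_1,\cdot)$, and the $x'$-block of $a$. If all reduced media are stable, then so is the original medium.

*Proof.* Let $\psi\in\mathcal S_\sigma(U,K,\lambda)$, with local approximations $\psi_k$. Mollification in $x_1$ preserves subsolutions, as in [BBC]. By closure and locality, we may therefore assume that the $\partial_1\psi_k$ are equi-Lipschitz and converge uniformly to $\partial_1\psi$.

Fix $\bar x$ and a small $\delta$, and put $p_1=\partial_1\psi(\bar x)$. On a small box around $\bar x$ we have $|\partial_1\psi_k-p_1|\le\delta$ for large $k\in\sigma$. All terms $\varepsilon_k\partial_1\partial_j\psi_k$ tend uniformly to zero. Put $K'=\{p':(p_1,p')\in K_{2\delta}\}$. Averaging over $x_1$ near $s$ and passing to the limit shows that each slice $\psi_k(s,\cdot)$ is a $(K',\lambda+C\delta)$-subsolution of the reduced medium.

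By stability, $\psi(s,\cdot)$ is a limit subsolution of the reduced medium along the full sequence. Hence, on the box,
$$\psi^s(x):=\psi(s,x')+p_1(x_1-s)\in\mathcal S(\cdot,K_{2\delta},\lambda+C\delta),\qquad|\psi^s-\psi|\le\delta|x_1-s|.$$

Glue approximations of the $\psi^s$, $s\in h\mathbb Z$, using a partition of unity in $x_1$ at scale $h$. Lemma 2 applies with $f=\psi$ and $E\le C\delta+o(1)$, where $C$ does not depend on $h$. Letting $h\to0$ shows that $\psi\in\mathcal S(\cdot,K_{C\delta},\lambda+C\delta)$ near $\bar x$. Locality and closure finish the proof. ∎

## 6. Definable geometry

Fix a polynomially bounded o-minimal expansion of the real field in a *countable* language. In Sections 6 and 7, "definable" means definable without parameters, so there are countably many definable sets. We use definable choice and the uniform bound on the number of connected components in a definable family [vdD].

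Let $(c_q)$ be a definable family of colourings of $\mathbb R^n$, $n\ge1$. Each $\Gamma(c_q)$ has dimension less than $n$.

**Thinness.** These colourings are thin at all scales, with one constant. To see this, take a cubical grid of mesh $\theta\varepsilon$ with no vertex in $\Gamma=\Gamma(c_q)$. If a cube meets $\Gamma$, take a face of least dimension that meets it. The intersection of $\Gamma$ with the affine span of this face has a component in the relative interior of the face. The cubes meeting $B(z,2\varepsilon)$ give $O(\theta^{1-n})$ spans of positive dimension, and each span meets $\Gamma$ in boundedly many components. So only $O(\theta^{1-n})$ of these cubes meet $\Gamma$, which gives the volume bound.

**Lemma 7.** There are a definable family of nonempty finite sets $Z_q$, a constant $C$, and a definable family of vector fields $\xi_{q,x}$ on $\mathbb R^n$, for $x\notin Z_q$, such that
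$$|\xi_{q,x}(x)|=1,\qquad\operatorname{Lip}\xi_{q,x}\le\frac C{\operatorname{dist}(x,Z_q)},\qquad\text{the flow of }\xi_{q,x}\text{ preserves }\Gamma(c_q).\tag{9}$$

*Proof.* Add a definably chosen isolated point to $\Gamma(c_q)$, and call the result $X$. Split the parameter set according to $\dim X$. We use the theorem of Halupczok and Yin on uniformly Lipschitz stratifications [HY, §1.3, characterization (3) with $c=2$]. It gives the following.

There are closed sets $X^0\subset\dots\subset X^{n-1}=X$, definable uniformly in $q$, such that $X^0$ is finite and each $X^j\setminus X^{j-1}$ is empty or a $j$-dimensional $C^1$ manifold. Let $P_x$ be the orthogonal projection onto the tangent space at $x$. For $x=x_0\in X^j\setminus X^{j-1}$, form a chain: if $x_l\in X^i\setminus X^{i-1}$ with $i>0$, let $x_{l+1}$ be a point of $X^{i-1}$ nearest to $x$. The chain ends at some $x_m\in X^0$; this set is nonempty because it contains the isolated point. Put $\Pi_0=I$ and $\Pi_l=P_{x_1}\cdots P_{x_l}$. Then for $0\le l<m$,
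$$\|(I-P_x)\Pi_l\|\le C\frac{|x-x_1|}{|x-x_{l+1}|},\qquad\|(P_x-P_{x'})\Pi_l\|\le C\frac{|x-x'|}{|x-x_{l+1}|}.\tag{10}$$
The second bound holds for $x'\in X^j\setminus X^{j-1}$ with $|x-x'|\le|x-x_1|$. The constant does not depend on $q$.

We recall the extension argument of Mostowski and Parusiński [Mo, P]. Let $v$ be a $\mu$-Lipschitz field on $\mathbb R^n$ that is tangent to the strata in $X^{j-1}$. In particular it vanishes on $X^0$. Then
$$v(x)=\sum_{l<m}\Pi_l\big(v(x_l)-v(x_{l+1})\big),\qquad|x_l-x_{l+1}|\le2|x-x_{l+1}|.$$
By (10), for $x$ and $x'$ as above,
$$|(I-P_x)v(x)|\le C\mu\operatorname{dist}(x,X^{j-1}),\qquad|(P_x-P_{x'})v(x)|\le C\mu|x-x'|.$$
Hence $x\mapsto P_xv(x)$ is $C\mu$-Lipschitz on $X^j$: use the second bound when $|x-x'|<\operatorname{dist}(x,X^{j-1})$, and the first otherwise. Extend this field to $\mathbb R^n$ by McShane's formula in each coordinate. Repeating on the higher skeleta gives a $C\mu$-Lipschitz field tangent to all strata.

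Now put $Z_q=X^0$ and $X^n=\mathbb R^n$. Given $x\notin Z_q$, let $d_j=\operatorname{dist}(x,X^j)$. Fix a small rational $\kappa$, and take the least $j\ge1$ with $d_j\le\kappa d_{j-1}$. Then $d:=d_{j-1}\ge\kappa^nd_0$.

Let $y\in X^j$ be nearest to $x$, and let $e$ be a unit tangent vector at $y$. The field $(1-2|\cdot-y|/d)_+e$ vanishes on $X^{j-1}$. The extension argument turns it into a $(C/d)$-Lipschitz field $\xi$, tangent to all strata, with $\xi(y)=e$ and $C$ independent of $\kappa$. Thus $|\xi(x)|\ge1-C\kappa\ge1/2$, and we normalize. All choices can be made definably.

Tangency and uniqueness of trajectories show, by induction on $j$, that the flow preserves each closed set $X^j$. It fixes the added point, so it preserves $\Gamma(c_q)$. ∎

Call a sequence $(q_k)$ *decisive* if every definable set contains either all but finitely many $q_k$ or only finitely many. In model-theoretic terms, the types of the $q_k$ converge. We need three facts.

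**(D1)** Every sequence has a decisive subsequence, by diagonalization. Every sequence $\varepsilon_k\to0^+$ is decisive, by o-minimality.

**(D2)** If $(q_k)$ is decisive and $f$ is a definable real function, then $f(q_k)$ converges in $[-\infty,\infty]$. Indeed, $\{f<r\}$ is definable for every rational $r$.

**(D3)** Suppose $(q_k)$ is decisive and $(q_k,s_k)_{k\in\tau}$ is decisive for an infinite set $\tau$. Then $s_k$ can be defined for $k\notin\tau$ so that the whole sequence $(q_k,s_k)$ is decisive.

To prove (D3), list the definable sets that eventually contain $(q_k,s_k)_{k\in\tau}$. Let $D_j$ be the intersection of the first $j$. Its projection is definable and contains infinitely many $q_k$, hence all but finitely many. For $k\notin\tau$, choose $s_k$ with $(q_k,s_k)\in D_{j(k)}$, where $j(k)\to\infty$ slowly.

## 7. The stability theorem

A coloured medium is *tame* if $a$ is constant and $c_k=c_{q_k}$, where $(c_q)$ is a definable family and $(q_k)$ is a decisive sequence having $\varepsilon_k$ as one coordinate. Neither $a$ nor the $H^i$ need be definable.

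**Proposition 8.** Every tame medium is stable.

*Proof.* We use induction on $n$. For $n=0$ the operator is the number $H^{c_k}$, which is eventually constant.

Let $n\ge1$. Take any definable families satisfying (9), and write $Z_k=Z_{q_k}$. These sets have at most $m$ points, for some $m$. By (D2), the functions $\min(1,\operatorname{dist}(\cdot,Z_k))$ converge at rational points, and hence locally uniformly. The zero set $Z_\infty$ of the limit is finite.

### Step 1. The medium is stable outside $Z_\infty$

Let $\bar x\notin Z_\infty$, and choose a rational point $x_0$ close to it. By (9) and (D2), the fields $\xi_k=\xi_{q_k,x_0}$ are equi-Lipschitz for large $k$ and converge locally uniformly to a field $\xi$ with $e:=\xi(\bar x)\ne0$. We may assume $e_1\ne0$.

For small $\rho$, take a rational $r$ with $|r-\bar x_1|<\rho$, and let $P=\{x_1=r\}$. With $\mathrm{Fl}^k$ the flow of $\xi_k$, define
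$$\Phi_k(x'+se)=\mathrm{Fl}^k_s(x'),\qquad c_k'(x'+se)=c_k(x')\qquad(x'\in P).$$
The maps $\Phi_k$ converge locally uniformly to a map $\Phi$, and
$$\Phi_k(x'+se)-(x'+se)=\int_0^s\big(\xi_k(\mathrm{Fl}^k_t(x'))-e\big)\,dt.$$
So on $B(\bar x,\rho)$, for large $k$, we have $\operatorname{Lip}(\Phi_k-\mathrm{id})\le C\rho$ and $|\Phi_k-\mathrm{id}|\le C\rho^2$. The inverses exist on $B(\bar x,\rho/2)$, converge, and satisfy similar bounds.

The colour is constant along trajectories outside the invariant null set $\Gamma(c_k)$. Thus $c_k'=c_k\circ\Phi_k$ a.e. on $B(\bar x,\rho)$. Both colourings are thin, with constants independent of $k$ and $\rho$.

Since $r$ is rational, the restrictions $c_k|_P$ define tame media in dimension $n-1$. After an affine change of coordinates, the induction hypothesis and Lemma 6 show that the medium with colourings $c_k'$ is stable.

Now let $\psi\in\mathcal S_\sigma(\cdot,K,\lambda)$ near $\bar x$. Fix $\delta$ and take $\rho$ small. Lemma 5 and the stability just proved give
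$$\psi\circ\Phi\in\mathcal S'_\sigma(\cdot,K_\delta,\lambda+\delta)=\mathcal S'(\cdot,K_\delta,\lambda+\delta).$$
Lemma 5 for the inverse maps gives $\psi\in\mathcal S(\cdot,K_{2\delta},\lambda+2\delta)$ near $\bar x$. Locality and closure complete Step 1.

### Step 2. Subsolutions exist at each scale

It remains to take $\psi\in\mathcal S_\sigma(U,K,\lambda)$ and $\bar x\in Z_\infty\cap U$, and to show that $\psi\in\mathcal S(\cdot,K,\lambda)$ near $\bar x$. Choose a rational ball $B_0\ni\bar x$, of radius $\rho$, with $2B_0\Subset U$. Fix $\delta\in(0,1/5)$ and put $M_0=1+\max_K|p|$.

**Claim.** Let $\nu\in(0,1)$. For all large $k\in\mathbb N$, all $z\in B_0$ and all $s\in[\varepsilon_k,\rho]$, there is a $(K_{3\delta},\lambda+3\delta)$-subsolution on
$$W_k(z,s)=\{x\in B(z,s/2):\operatorname{dist}(x,Z_k)+\varepsilon_k>\nu s\}$$
that is within $\nu s$ of an $M_0$-Lipschitz function defined on $B(z,s)$.

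Suppose the claim fails at $(z_k,s_k)$ for infinitely many $k$. By (D1) and (D3), we can keep infinitely many of these pairs and define the others so that the full sequence $(q_k,z_k,s_k)$ is decisive. The conditions $z_k\in B_0$ and $\varepsilon_k\le s_k\le\rho$ are definable, so they hold for all large $k$. Rescale:
$$\tilde c_k(y)=c_k(z_k+s_ky),\qquad\tilde Z_k=(Z_k-z_k)/s_k,\qquad\tilde\varepsilon_k=\varepsilon_k/s_k.$$
By (D2), $\tilde\varepsilon_k\to\tilde\varepsilon\in[0,1]$.

For large $k\in\sigma$ there is a $(K_\delta,\lambda+\delta)$-subsolution $\psi_k$ on $2B_0$. The functions
$$\tilde\psi_k(y)=\big(\psi_k(z_k+s_ky)-\psi_k(z_k)\big)/s_k$$
are $M_0$-Lipschitz $(K_\delta,\lambda+\delta)$-subsolutions on $B(0,1)$ for $(\tilde\varepsilon_k,\tilde c_k)$.

*Case $\tilde\varepsilon=0$.* The rescaled medium is tame, and (9) is invariant under rescaling. Let $\tilde\psi$ be a subsequential limit of the $\tilde\psi_k$. Step 1, applied to the rescaled medium, shows that $\tilde\psi$ is a limit subsolution on $B(0,1)\setminus\tilde Z_\infty$ along the *full* sequence. For large $k$, the rescaled sets $W_k(z_k,s_k)$ lie in a fixed compact subset of this domain. So the claim holds at $(z_k,s_k)$ for all large $k$, a contradiction.

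*Case $\tilde\varepsilon>0$.* Apply Lemma 4 to $\tilde\psi_l$, for a large $l\in\sigma$, with tolerance $\min(\delta,\nu)$. Call the result $\hat\phi$. The constants $\theta$ and $M$ do not depend on $l$.

By (D2), for each colour $i$ the functions $\min(1,\operatorname{dist}(\cdot,\{\tilde c_k=i\}))$ converge locally uniformly. Hence, for large $k$ and $l$, every $y\in B(0,1/2)$ is within $\theta\tilde\varepsilon_l$ of a point $y'$ with $\tilde c_l(y')=\tilde c_k(y)$. Also $M|\tilde\varepsilon_k/\tilde\varepsilon_l-1|$ is small. By (8), $\hat\phi$ is a $(K_{3\delta},\lambda+3\delta)$-subsolution on $B(0,1/2)$ for all large $k$. This is again a contradiction, and the claim is proved.

### Step 3. Gluing the scales

Choose $\rho_0$ so that $\bar B(\bar x,2\rho_0)$ lies in $B_0$ and meets $Z_\infty$ only at $\bar x$. We construct, for all large $k$, a $(K_{4\delta},\lambda+4\delta)$-subsolution $\phi_k^*$ on $B(\bar x,\rho_0/2)$.

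The sets $Y_k=Z_k\cap\bar B(\bar x,2\rho_0)$ are nonempty for large $k$ and shrink to $\bar x$. Fix a large $N$, and put
$$Q=N^{3(m^2+1)},\qquad\nu=\frac1{8NQ}.$$

Call a radius $r\in\{\rho_0N^{-3l}:l\ge0\}$ a *gap* if no distance between two points of $Y_k$ lies in $[r/N^2,2r]$. These intervals are disjoint, so at most $m^2$ radii are not gaps. For large $k$, the radius $\rho_0$ is a gap. List the gaps that are at least $N\varepsilon_k$ as $\rho_0=r_0>\dots>r_J$. Then
$$N^3\le r_j/r_{j+1}\le Q,\qquad r_J<QN\varepsilon_k.$$

At level $j$, the set $Y_k$ splits into clusters of diameter less than $r_j/N^2$, at mutual distance greater than $2r_j$. Choose one centre in each cluster. The balls $B(z,r_j)$ of level $j$ are disjoint. Each ball of level $j+1$ lies in $B(z,r_j/N)$ for a unique centre $z$ of level $j$, its parent. Consequently *the annuli $\mathcal A(z,r_j)$, over all centres and all levels, are pairwise disjoint*.

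For a centre $z$ of level $j<J$, set
$$R_{j,z}=B(z,r_j)\setminus\bigcup_{z'}\bar B(z',r_{j+1}/N),$$
where $z'$ runs over the centres of level $j+1$. Set $R_{J,z}=B(z,r_J)$.

We have $R_{j,z}\subset W_k(z,2r_j)$. For $j<J$, this holds because points of $R_{j,z}$ are at distance at least $r_j/(2NQ)>2\nu r_j$ from $Z_k$. For $j=J$, it holds because $2\nu r_J<\varepsilon_k$.

The claim gives a subsolution on each $R_{j,z}$, within $2\nu r_j$ of an $M_0$-Lipschitz function. A region $R_{j+1,z'}$ overlaps its parent's region in $\mathcal A(z',r_{j+1})$. Proceeding down the levels, add constants so that the two Lipschitz functions agree at $z'$. Since $2\nu r_j\le r_{j+1}/N$, the two subsolutions then differ by at most $(2M_0+2)|x-z'|$ on this annulus.

Join them by logarithmic gluing. The annuli are disjoint, so the errors (4) do not accumulate, although $J\to\infty$ with $k$. For $N$ large, independently of $k$, this gives $\phi_k^*$.

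### Step 4. Conclusion

Normalize $\phi_k^*(\bar x)=\psi(\bar x)$, and fix $r<\rho_0/2$. By Step 1, for all large $k$ there is a $(K_\delta,\lambda+\delta)$-subsolution on $\{r/N<|x-\bar x|<\rho_0\}$ within $r/N$ of $\psi$. On $\mathcal A(\bar x,r)$ it differs from $\phi_k^*$ by at most $(2M_0+1)|x-\bar x|$.

For $N$ large, logarithmic gluing gives a $(K_{5\delta},\lambda+5\delta)$-subsolution on $B(\bar x,\rho_0)$ within $(2M_0+1)r$ of $\psi$. Since $r$ and $\delta$ are arbitrary, $\psi\in\mathcal S(B(\bar x,\rho_0),K,\lambda)$. ∎

## 8. Proofs of Theorems 1–3

Assume (A), (H), (G), and fix $\varepsilon_k\to0$. The *frozen medium* at $\bar x$ has matrix $a(\bar x)$ and Hamiltonian $F(\bar x,\beta_{\bar x}(y),p)$. Denote its classes of limit subsolutions by $\mathcal S^{\bar x}$, and let $\Phi$ be the chart in (G).

**Lemma 9.** The frozen medium is stable. Moreover, for every $\sigma$ and every $\delta>0$:

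- If $\psi\in\mathcal S_\sigma(\cdot,K,\lambda)$ near $\bar x$, then $\psi\circ\Phi^{-1}\in\mathcal S^{\bar x}_\sigma(\cdot,K_\delta,\lambda+\delta)$ near $0$.
- If $\psi\in\mathcal S^{\bar x}_\sigma(\cdot,K,\lambda)$ near $0$, then $\psi\circ\Phi\in\mathcal S_\sigma(\cdot,K_\delta,\lambda+\delta)$ near $\bar x$.

*Proof.* Cover $\Xi$ by finitely many small disjoint cubes that meet it, and choose a point $e_i\in\Xi$ in each. Let $c(y)$ be the index of the cube containing $\beta_{\bar x}(y)$, and put $H^i=F(\bar x,e_i,\cdot)$. For $p\in K_1$, the function $H^{c(y)}(p)$ approximates the frozen Hamiltonian as closely as we wish. Likewise, $H^{c(\Phi(x))}(p)$ approximates $H(x,p)$ near $\bar x$.

The real field with the colour classes of $c$ as predicates is a polynomially bounded o-minimal structure in a finite language. By (D1) and Proposition 8, the coloured medium with data $(a(\bar x),c)$ is stable. Refining the cubes and using closure shows that the frozen medium is stable.

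The colouring $c\circ\Phi$ is thin near $\bar x$ at small scales, because $\Phi$ is bi-Lipschitz there. The two implications follow from Lemma 5 on sufficiently small neighbourhoods. ∎

### Proof of Theorem 1

By Lemma 9, locality and closure, the original medium is stable for every sequence $\varepsilon_k\to0$. Interlacing two sequences shows that $\mathcal S$ does not depend on the sequence. Hence $A$ does not depend on it either.

For $g\in C_b^2$, Lemma 1 gives compactness, and Proposition 3 identifies every subsequential limit with (2). Uniform approximation extends the result to bounded uniformly continuous $g$. The minimum is attained because $A$ is lower semicontinuous with compact sublevel sets. ∎

### Proof of Theorem 2

An absolutely continuous path satisfies $\dot\gamma(s)\in T_{\gamma(s)}$ for a.e. $s$. Indeed, this holds at every point of differentiability that is not isolated in the preimage of its stratum.

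*First, $L(x,v)\le\bar L(x,v)$ for $v\in T_x$.* Let $(B,\psi,\lambda)$ be admissible, with $x\in B$, and fix $\delta>0$. By Lemma 9, $\phi=\psi\circ\Phi^{-1}$ is a limit subsolution of the frozen medium near $0$, at level $\lambda+\delta$.

Mollify $\phi$ and its approximations along $T_x$, obtaining $\phi^\eta$ and subsolutions $\phi_k^\eta$. Their tangential gradients converge uniformly near $0$. For $y_0\in T_x$ near $0$, a subsequence of
$$\big(\phi_k^\eta(y_0+\varepsilon_ky)-\phi_k^\eta(y_0)\big)/\varepsilon_k$$
therefore converges to $p\cdot y+w(y)$, where $p=D_{T_x}\phi^\eta(y_0)$ and $w$ is Lipschitz and $T_x$-invariant. Since $\beta_x(y_0+\varepsilon_ky)=\beta_x(y)$, the function $w$ satisfies (3) at level $\lambda+\delta$. Thus
$$-D_{T_x}\phi^\eta(y_0)\cdot v\le\bar L(x,v)+\lambda+\delta.$$
Integrate from $0$ to $hv$, and let $\eta\to0$ and then $h\to0$. Since $D\Phi(x)=I$, we get $-D_\uparrow\psi(x)(v)-\lambda\le\bar L(x,v)+\delta$, as required. In particular, $\int\bar L(\gamma,\dot\gamma)=\infty$ whenever $A(\gamma)=\infty$.

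*Conversely, suppose $A(\gamma)<\infty$.* For a.e. $s$ we have $v=\dot\gamma(s)\in T_x$, where $x=\gamma(s)$, and $h^{-1}A(\gamma|_{[s,s+h]})\to L(x,v)$.

Fix such an $s$, and let $w$ satisfy (3) for some $p\in T_x$ and $\lambda$. The functions $p\cdot y+\varepsilon_kw(y/\varepsilon_k)$ are subsolutions of the frozen medium. A subsequential limit $\phi$ equals $p\cdot y$ on $T_x$. By Lemma 9, $\phi\circ\Phi$ is admissible near $x$ at level $\lambda+\delta$. Using it in (5) gives
$$L(x,v)\ge-p\cdot v-\lambda-\delta.$$
Hence $L(x,v)\ge\bar L(x,v)$. ∎

### Proof of Theorem 3

The Hamiltonian $ap\cdot p-b\cdot p$ satisfies (H) and (G). The function $e^{-u^\varepsilon/\varepsilon}$ solves the Kolmogorov equation, so the Itô–Krylov formula gives
$$S_t^\varepsilon g(x):=-\varepsilon\log\mathbb E_xe^{-g(X_t^\varepsilon)/\varepsilon}=u^\varepsilon(t,x).$$
Write $S_tg$ for the limit (2). It is bounded and uniformly continuous in $x$.

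Since $a$ and $b$ are bounded, the laws of $X^\varepsilon$ are exponentially tight, uniformly for starting points in compact sets. Consequently $S_t^\varepsilon g^\varepsilon\to S_tg$ locally uniformly whenever the $g^\varepsilon$ are uniformly bounded and converge locally uniformly to $g$.

Let $\Psi(\gamma)=\sum_{j\le m}g_j(\gamma(t_j))$, with bounded uniformly continuous $g_j$. The Markov property, induction on $m$ and the additivity of $A$ give
$$-\varepsilon\log\mathbb E_xe^{-\Psi(X^\varepsilon)/\varepsilon}\longrightarrow\inf(A+\Psi),$$
where we set $A=\infty$ on paths not starting at $x$.

By exponential tightness, every sequence $\varepsilon_k\to0$ has a subsequence satisfying a large deviation principle with some good rate function $I$ [DZ, Lemma 4.1.23]. Varadhan's lemma gives $\inf(I+\Psi)=\inf(A+\Psi)$.

Fix a path $\gamma^*$ and a dense sequence $(t_j)$ in $[0,T]$. Take
$$\Psi(\gamma)=m\sum_{j\le m}\min(1,|\gamma(t_j)-\gamma^*(t_j)|)$$
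and let $m\to\infty$. Both $I$ and $A$ have compact sublevel sets, so $I(\gamma^*)=A(\gamma^*)$. Thus the rate function is $A$ along every such subsequence, and the full family satisfies the large deviation principle. ∎

## 9. Proof of Theorem 4

Let $b(x)=-(\operatorname{sgn}x_1,\operatorname{sgn}x_2)$ and
$$H(x,p)=2(|p|-10)_+-b(x)\cdot p-\ell(x),\qquad|\ell|\le1.$$
This Hamiltonian satisfies (H). All comparison functions below have gradient at most $10$. For such functions, (1) reads
$$u_t=\varepsilon\operatorname{tr}(aD^2u)+b\cdot Du+\ell.\tag{11}$$
Put
$$a_\kappa=\begin{pmatrix}1&\kappa\\\kappa&1\end{pmatrix},\qquad\chi_\tau(x)=\sum_{i=1}^2(x_i^2+\tau^2)^{1/2}.$$
Then $\operatorname{tr}(a_\kappa D^2\chi_\tau)\le2/\tau$ and $b\cdot D\chi_\tau\le0$. Moreover, $b\cdot D\chi_\tau\le-1/2$ for $|x|\ge2\tau$.

**Part 1.** Take $\ell(x)=\operatorname{sgn}(x_1x_2)$.

First let $a=I$. Let $T_0$ be the hitting time of $0$ for $dY=-\operatorname{sgn}Y\,dt+\sqrt{2\varepsilon}\,dW$, and put
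$$f(s,r)=\mathbb E_r\operatorname{sgn}Y_s=\operatorname{sgn}(r)\,\mathbb P_r(T_0>s).$$
The solution of (11) with zero initial data is $\int_0^tf(s,x_1)f(s,x_2)\,ds$. The function $f$ is nondecreasing in $r$, with $|f|\le1$ and $\int_0^\infty f(s,r)\,ds=r$. So this solution is $1$-Lipschitz in each variable, and it equals $u^\varepsilon$. In particular, $u(t,0)=0$.

Next let $\theta=1/8$ and $\kappa=1-\theta^2$. Define $h$ by $h(0)=0$ and $h'(r)=\max(-1,\min(1,r/\theta))$. Put
$$w(y)=\theta h(y_1+y_2)-h(y_1-y_2).$$
Almost everywhere,
$$\operatorname{tr}(a_\kappa D^2w)\ge2\cdot\mathbf 1_{\{|y_1+y_2|<\theta\}}-2\theta,\qquad b\cdot Dw\ge2|h'(y_1-y_2)|\mathbf 1_{\{y_1y_2<0\}}-2\theta.$$
If $y_1y_2<0$, then either $|y_1-y_2|\ge\theta$ or $|y_1+y_2|<\theta$. Therefore
$$\operatorname{tr}(a_\kappa D^2w)+b\cdot Dw+\ell\ge1-4\theta=\tfrac12.$$
It follows that
$$\underline u(t,x)=(\tfrac12-2\sqrt\varepsilon)t+\varepsilon w(x/\varepsilon)-\chi_{\sqrt\varepsilon}(x)$$
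is a subsolution for $a=a_\kappa$, with $\underline u(0,\cdot)\le0$. So $u(t,0)\ge t/2$ for this matrix. For $a=a_{-\kappa}$, the function $-\underline u(t,x_1,-x_2)$ is a supersolution, and $u(t,0)\le-t/2$.

By the usual stability argument, with Bony's maximum principle for strong solutions, all three limits are Ishii solutions of the same first-order Cauchy problem. At $(t,0)$ with $t>0$, the limit for $a=I$ lies strictly between the other two.

**Part 2.** Choose a smooth function $\vartheta:(0,\infty)\to(0,\pi/2)$, constant for $r\ge1$, such that as $r\to0$,
$$r\vartheta'(r)\to0,\qquad\liminf\vartheta=0,\qquad\limsup\vartheta=\pi/2.$$
In polar coordinates, let $\ell$ be the indicator function of $\{0<(\varphi\bmod\pi/2)<\vartheta(r)\}$. The origin, the eight smooth boundary arcs and the eight open regions form a stratification. It is Whitney regular, because $r\vartheta'(r)\to0$ makes the angle between tangent and radial directions tend to zero at the origin.

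For each $\ell_\infty\in\{0,1\}$ there is a sequence $\varepsilon_k\to0$ such that $e_k(y):=|\ell(\varepsilon_ky)-\ell_\infty|\to0$ a.e. Fix $\tau$, and let $z_k\ge0$ be the bounded solution of
$$z_k-\Delta z_k=e_k\mathbf 1_{B(0,2\tau)}.$$
As in Lemma 4, $\|z_k\|_{C^1}\to0$. For large $k$, the function $w_k=2\chi_\tau+z_k\ge0$ therefore satisfies
$$\Delta w_k+b\cdot Dw_k+e_k\le5/\tau.$$
Comparison gives
$$|u^{\varepsilon_k}(t,x)-\ell_\infty t|\le\varepsilon_kw_k(x/\varepsilon_k)+5t/\tau.$$
Letting $k\to\infty$ and then $\tau\to\infty$ yields $u^{\varepsilon_k}(1,0)\to\ell_\infty$. Both $0$ and $1$ are therefore subsequential limits. ∎

## References

- [BBC] G. Barles, A. Briani, E. Chasseigne, *A Bellman approach for two-domains optimal control problems in $\mathbb R^N$*, arXiv:1112.3727.
- [BBCI] G. Barles, A. Briani, E. Chasseigne, C. Imbert, *Flux-limited and classical viscosity solutions for regional control problems*, arXiv:1611.01977.
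- [BC] G. Barles, E. Chasseigne, *An Illustrated Guide of the Modern Approaches of Hamilton–Jacobi Equations and Control Problems with Discontinuities*, arXiv:1812.09197.
- [BDE] M. Boué, P. Dupuis, R. S. Ellis, *Large deviations for small noise diffusions with discontinuous statistics*, Probab. Theory Related Fields 116 (2000), 125–149.
- [BH] A. Bressan, Y. Hong, *Optimal control problems on stratified domains*, Netw. Heterog. Media 2 (2007).
- [CS1] T.-S. Chiang, S.-J. Sheu, *Large deviation of diffusion processes with discontinuous drift and their occupation times*, Ann. Probab. 28 (2000), 140–165.
- [CS2] T.-S. Chiang, S.-J. Sheu, *Small perturbation of diffusions in inhomogeneous media*, Ann. Inst. H. Poincaré Probab. Statist. 38 (2002), 285–318.
- [DE] P. Dupuis, R. S. Ellis, *The large deviation principle for a general class of queueing systems I*, Trans. Amer. Math. Soc. 347 (1995).
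- [DEO] A. Dermoune, K. Es-Sebaiy, Y. Ouknine, *Large deviation for lasso diffusion process*, arXiv:1610.00194.
- [DF] G. Dal Maso, H. Frankowska, *Uniqueness of solutions to Hamilton–Jacobi equations arising in the Calculus of Variations*, arXiv, June 2000.
- [DZ] A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
- [GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
- [HY] I. Halupczok, Y. Yin, *Lipschitz stratifications in power-bounded o-minimal fields*, J. Eur. Math. Soc. 20 (2018); arXiv:1509.02376.
- [I] I. Ignatiouk-Robert, *Large deviations for processes with discontinuous statistics*, Ann. Probab. 33 (2005).
- [IN] C. Imbert, V. D. Nguyen, *Effective junction conditions for degenerate parabolic equations*, arXiv:1601.01862.
- [LS] P.-L. Lions, P. E. Souganidis, *Viscosity solutions for junctions: well posedness and stability*, Rend. Lincei Mat. Appl. 27 (2016), 535–545.
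- [LU] O. A. Ladyzhenskaya, N. N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press, 1968.
- [Mo] T. Mostowski, *Lipschitz equisingularity*, Dissertationes Math. 243 (1985).
- [P] A. Parusiński, *Lipschitz properties of semi-analytic sets*, Ann. Inst. Fourier 38 (1988).
- [vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.
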